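\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,esint,geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\N{{\mathbb N}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\M{{\bf M}}
\newcommand\e{\varepsilon}
\newcommand\dx{\,\mathrm{d}x}
\newcommand\one{{\bf 1}}
\newcommand\fh{f_{\rm hom}}
\newcommand\Fh{F_{\rm hom}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\numberwithin{equation}{section}

\title[Homogenization with $(p,q)$-growth]{Validity and failure of homogenization for nonconvex integral functionals with $(p,q)$-growth}
\author{Claude}
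\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the homogenization of vectorial integral functionals whose integrand lies between $|\xi|^p$ and $C(1+|\xi|^q)$ and need not be comparable to a convex function. For every dimension $d\ge2$ and all $1<p<q$ we construct a periodic Carath\'eodory integrand of this kind for which the $\Gamma$-limit does not exist. Thus the theorem of Braides and M\"uller does not survive any gap between the exponents. We also determine exactly when homogenization holds on regular maps. If $q\le pd/(d-1)$, then for every stationary ergodic integrand the $\Gamma$-limit exists almost surely on $W^{1,q}$ and is given by the cell formula; the same holds on the whole space if the phases are comparable to each other. If $q>pd/(d-1)$, there is a periodic composite of finitely many quasiconvex phases whose $\Gamma$-limit fails to exist at a piecewise affine map, and for which no subsequence converges to an integral functional.
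\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}
A basic principle of homogenization is that a periodic medium has effective properties, and that these do not depend on how the period is sent to zero. For variational integrals, the principle is expressed by the existence of a $\Gamma$-limit; we refer to \cite{BD,DM} for the general theory. This paper examines how far it holds when the growth of the energy from above differs from its growth from below.

\noindent{\bf The variational setting.}
Let
\[
F_\e(u)=\int_U f\Big(\frac x\e,Du\Big)\dx,\qquad u\colon U\subset\R^d\to\R^N,
\]
where $f$ is periodic, or random and stationary, in the first variable, and
\begin{equation}\label{pq}
|\xi|^p\le f(x,\xi)\le C(1+|\xi|^q),\qquad 1<p\le q<\infty .
\end{equation}
For periodic $f$ and $q=p$, Braides \cite{Br} and M\"uller \cite{Mu} proved that $F_\e$ $\Gamma$-converges to $\int_U\fh(Du)\dx$, where
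\begin{equation}\label{cellintro}
\fh(\xi)=\lim_{t\to\infty}\inf\Big\{\fint_{(0,t)^d}f(x,\xi+D\varphi)\dx:\ \varphi\in W^{1,1}_0((0,t)^d,\R^N)\Big\}.
\end{equation}
No convexity of any kind is needed. The stochastic version is due to Dal Maso and Modica \cite{DMM} for convex integrands, and to Messaoudi and Michaille \cite{MM} for nonconvex ones.

\noindent{\bf Nonstandard growth.}
Most extensions to $q>p$ assume \emph{convex growth}: $f$ is comparable to an integrand which is convex in $\xi$. This is the setting of \cite[Chapter 21]{BD}, where $q$ is below the Sobolev conjugate of $p$, and of Anza Hafsa and Mandallena \cite{AM} and Duerinckx and Gloria \cite{DG}, where $p>d$ and no polynomial upper bound is needed. For convex $f$, Ruf and Sch\"affner \cite{RS} reached $p>d-1$, and mere superlinearity under a monotonicity condition. Recently, Aruta, Prinari and Solombrino \cite{APS} treated arbitrary $1<p\le q<\infty$ when the convex bound is a generalized Orlicz function $g(x,|\xi|)$. In \cite{AMZ}, where $p>d$, the bound is a quasiconvex function $W(\xi)$, but it has to satisfy
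\begin{equation}\label{nobump}
W(t\xi+(1-t)\zeta)\le C(1+W(\xi)+W(\zeta)),\qquad 0\le t\le1 .
\end{equation}
All these assumptions allow one to join two competitors with a cut-off function. They exclude energies as simple as
\begin{equation}\label{neo}
f(x,\xi)=\alpha(x)|\xi|^p+\gamma(x)|\det\xi-1|^r,\qquad N=d,\quad rd>p .
\end{equation}
It is natural to ask whether convex growth is only a device of the proofs, at least when $q$ is close to $p$ or when $p>d$. To our knowledge, no periodic integrand satisfying \eqref{pq} was known for which the $\Gamma$-limit fails to exist.

\noindent{\bf Description of the results.}
We answer this question for all exponents, in every dimension $d\ge2$.
\begin{enumerate}
\item[(A)] \emph{For every $q>p$, periodic homogenization can fail} (Theorem \ref{thmsmall}). For $N$ large there are a periodic Carath\'eodory integrand satisfying \eqref{pq} and a map $u\in W^{1,p}$, singular at one point, such that the $\Gamma$-limsup at $u$ is finite along one sequence of periods, while the $\Gamma$-liminf is infinite along another.
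\item[(B)] \emph{For $q\le pd/(d-1)$, it can fail only outside $W^{1,q}$} (Theorem \ref{thmpos}). For every stationary ergodic Borel integrand, \eqref{cellintro} gives a lower bound everywhere, and it gives the $\Gamma$-limit on $W^{1,q}$. If $f$ is comparable to an arbitrary function of $\xi$ alone, then full $\Gamma$-convergence holds.
\item[(C)] \emph{For $q>pd/(d-1)$, it can fail on piecewise affine maps} (Theorem \ref{thmlarge}). This happens already for $N=2$ and a periodic composite of finitely many quasiconvex phases. For this composite, no subsequence $\Gamma$-converges to an integral functional.
\end{enumerate}
By (A) and (C), convex growth cannot simply be dropped from \cite{BD,AM,DG,APS}, however large $p$ and however small $q-p$ may be. Statement (B) is proved for Orlicz bounds. It gives a complete stochastic homogenization theorem for \eqref{neo} when $r\le p/(d-1)$ and $\alpha,\gamma$ are bounded away from $0$ and $\infty$, for instance for $\alpha|\xi|^2+\gamma(\det\xi-1)^2$ in the plane. It does not contain the results on convex growth, which allow larger gaps.

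The exponent $pd/(d-1)$ comes from the relaxation theory of Fonseca and Mal\'y \cite{FM} and Bouchitt\'e, Fonseca and Mal\'y \cite{BFM}, who work strictly below it. The proof of (B) rests on their idea that extending a map from a sphere improves the integrability of its gradient. We apply it on many small overlapping balls.

For (A) we construct a self-similar singularity which cannot be smoothed at finite cost, and whose small copies are of no help in doing so. The medium offers a smooth core for this singularity, but only at a sparse sequence of amplitudes. The core is useful only if the period matches one of these amplitudes.

For (C) we encode in the gradient a hierarchical tiling, in the spirit of Robinson \cite{Ro} and of the error-tolerant tilings of \cite{DRS}. Information at scale $2^n$ travels along tubes of unit width which carry gradients of size $2^{nd/q}$; thin tubes play a related role in Mal\'y's counterexample to lower semicontinuity \cite{Ma}. Corrupting one such tube costs $2^{nd}$, the volume of the region it controls. The tubes have volume fraction $2^{-n(d-1)}$, so the whole hierarchy has finite $p$-energy per unit volume exactly when $q>pd/(d-1)$.

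\noindent{\bf Outline of the paper.}
Section \ref{secnot} contains the notation and a rigidity lemma. We prove (B) in Section \ref{secpos}, (A) in Section \ref{secsmall} and (C) in Section \ref{seclarge}. The last section is independent of the two preceding ones.

\section{Notation and Background}\label{secnot}
Throughout, $d\ge2$, $\kappa=d/(d-1)$, and $U\subset\R^d$ is a nonempty bounded Lipschitz open set. Matrices in $\M^{N\times d}$ carry the Frobenius norm, and $u_\xi(x)=\xi x$. Cubes and boxes have sides parallel to the axes. For a ball $B$, $tB$ is the concentric ball with $t$ times the radius; for other sets, $tE=\{tx:x\in E\}$. We write $v_E=\fint_Ev$. Periodic means $\Z^d$-periodic.

Given an integrand $f\ge0$ and an open set $V$, we set $F_\e(u,V)=\int_Vf(x/\e,Du)\dx$ if $u\in W^{1,1}(V,\R^N)$, and $F_\e(u,V)=+\infty$ otherwise. Along a sequence $\e_k\to0$ we define
\[
F'(u)=\inf\{\liminf_kF_{\e_k}(u_k,U)\},\qquad F''(u)=\inf\{\limsup_kF_{\e_k}(u_k,U)\},
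\]
where the infima are over all $u_k\to u$ in $L^1(U,\R^N)$. The family $F_\e$ $\Gamma$-converges to $F$ if $F'=F''=F$ along every sequence.

\begin{rem}\label{remmin}
Suppose that $F''(u)$ along one sequence is smaller than $F'(u)$ along another. Then for large $t$ the values $\inf_v\{F_\e(v,U)+t\|v-u\|_{L^1}\}$ have no limit as $\e\to0$; see \cite[Chapter 9]{DM}. Our counterexamples are therefore also counterexamples to the convergence of minimum values.
\end{rem}

A convex function $g\colon[0,\infty)\to[0,\infty)$ with $g(0)=0<g(1)$ is called \emph{admissible} if $g(t)/t^{p^-}$ is nondecreasing and $g(t)/t^{p^+}$ is nonincreasing for some $1<p^-\le p^+<\infty$. Then $g(s+t)\le C(g(s)+g(t))$, and $g^\kappa$ is admissible too. On a cube $P$ of side $\rho$, the usual potential estimate and Jensen's inequality give
\begin{equation}\label{poinc}
\int_Pg\big(|v-v_P|/\rho\big)\dx\le C\int_Pg(|Dv|)\dx .
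\end{equation}

Both counterexamples use the following form of Ne\v cas' inequality.

\begin{lemma}\label{rigid}
Let $P$ be an open box, let $1<q<\infty$, and let $M\in\M^{2\times d}$ have as rows two distinct coordinate vectors $e_i,e_{i'}$. If $w\in W^{1,1}(P,\R^2)$, $\tau\colon P\to\R$ is measurable and $R=Dw-\tau M\in L^q$, then
$\|\tau-\tau_P\|_{L^q(P)}\le C(P,q)\|R\|_{L^q(P)}$.
\end{lemma}
\begin{proof}
We have $\tau\in L^1(P)$. Since $Dw$ is curl-free, $\partial_l\tau=\partial_iR_{1l}-\partial_lR_{1i}$ for $l\ne i$, and $\partial_i\tau=\partial_{i'}R_{2i}-\partial_iR_{2i'}$. By Bogovskii's theorem \cite[Section III.3]{Ga}, each $\phi\in C_c^\infty(P)$ of mean zero is the divergence of some $Z\in C_c^\infty(P,\R^d)$ with $\|DZ\|_{L^{q'}}\le C\|\phi\|_{L^{q'}}$. Hence $|\int_P\tau\phi|\le C\|R\|_{L^q}\|\phi\|_{L^{q'}}$, and the claim follows by duality.
\end{proof}

\section{Stochastic homogenization without convex growth}\label{secpos}
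Let $\{\tau_z\}_{z\in\Z^d}$ be an ergodic measure-preserving action on a complete probability space $(\Omega,\mathcal F,\mathbb P)$. We consider $f\colon\Omega\times\R^d\times\M^{N\times d}\to[0,\infty)$ and $a\colon\Omega\times\R^d\to[0,\infty)$, measurable for the product of $\mathcal F$ and the Borel $\sigma$-algebras. We assume:
\begin{enumerate}
\item[(H1)] (\emph{stationarity}) $f(\tau_z\omega,x,\xi)=f(\omega,x+z,\xi)$, the same holds for $a$, and $\bar a=\mathbb E\int_{(0,1)^d}a\dx<\infty$;
\item[(H2)] (\emph{growth}) $g(|\xi|)-a(\omega,x)\le f(\omega,x,\xi)\le G(|\xi|)+a(\omega,x)$, with $g$ and $G$ admissible;
\item[(H3)] (\emph{gap}) $G\le\beta(1+g^\kappa)$ for some $\beta\ge1$.
\end{enumerate}
For \eqref{pq}, condition (H3) means $q\le\kappa p$. In one statement we also assume:
\begin{enumerate}
\item[(H4)] (\emph{comparable phases}) $W(\xi)-a(\omega,x)\le f(\omega,x,\xi)\le\beta W(\xi)+a(\omega,x)$ for some Borel function $W\ge0$.
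\end{enumerate}
We usually omit $\omega$. Define
\[
\mu_\xi(V)=\inf\{F_1(v,V):v\in u_\xi+W^{1,1}_0(V,\R^N)\},\qquad \fh(\xi)=\inf_{n\ge1}n^{-d}\,\mathbb E\,\mu_\xi((0,n)^d).
\]
Let $\Fh(u)=\int_U\fh(Du)\dx$ on $W^{1,1}(U,\R^N)$, and $\Fh=+\infty$ elsewhere. The aim of this section is the following theorem.

\begin{thm}\label{thmpos}
Assume {\rm(H1)--(H3)}. There is a set $\Omega'$ of full measure such that, for every $\omega\in\Omega'$, every $U$ and every sequence $\e_k\to0$:
\begin{enumerate}
\item $F'(u)\ge\Fh(u)$ for all $u\in L^1(U,\R^N)$;
\item $F'(u)=F''(u)=\Fh(u)$ for all $u\in W^{1,1}(U,\R^N)$ with $G(|Du|)\in L^1(U)$;
\item if {\rm(H4)} holds, then $F'(u)=F''(u)=\Fh(u)$ for all $u\in L^1(U,\R^N)$.
\end{enumerate}
In {\rm(2)} and {\rm(3)}, if $\Fh(u)<\infty$, the recovery sequence can be chosen in $u+W^{1,1}_0(U,\R^N)$.
\end{thm}

We begin with the cell formula, following \cite{DMM}.

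\begin{lemma}\label{cell}
The function $\fh$ is continuous, and $g(|\xi|)-\bar a\le\fh(\xi)\le G(|\xi|)+\bar a$. On a set $\Omega'$ of full measure, for all $\xi$, all cubes $Q$ and all bounded Borel sets $V$ with $|\partial V|=0$,
\[
\lim_{\e\to0}\e^d\mu_\xi(Q/\e)=|Q|\fh(\xi),\qquad \lim_{\e\to0}\int_Va(x/\e)\dx=\bar a|V| .
\]
\end{lemma}
\begin{proof}
The bounds follow from (H2) and Jensen's inequality. For fixed $\xi$, $\mu_\xi$ is an integrable stationary subadditive process; it is measurable by the projection theorem, since $W^{1,1}_0$ is separable and $\mathcal F$ is complete. By \cite{AK}, almost surely $\mu_\xi(nQ)/|nQ|\to\fh(\xi)$ and $\fint_{nQ}a\to\bar a$ as $n\to\infty$ in $\N$, for all cubes $Q$ with integer vertices.

Given any cube $Q$, take cubes $Q'\Subset Q\Subset Q''$ with rational vertices, and multiples $n=n(\e)$ of their common denominator with $n\e\to1$. Then $nQ'\Subset Q/\e\Subset nQ''$ for small $\e$. This proves the statement about $a$ for cubes, and hence for $V$.

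Next, let $P'\Subset P$ be cubes, and let $|\xi|,|\xi'|\le R$ with $|\xi-\xi'|\diam P\le\dist(P',\partial P)$. Interpolating between two affine maps in $P\setminus P'$ gives
\begin{equation}\label{compare}
\mu_\xi(P)\le\mu_{\xi'}(P')+\int_{P\setminus P'}\big(G(R+1)+a\big)\dx .
\end{equation}
With $\xi'=\xi$ and the inclusions above, this gives the first limit almost surely for fixed $\xi$ and all $Q$. With concentric cubes it then gives $|\fh(\xi)-\fh(\xi')|\le C_R|\xi-\xi'|$. Finally, let $\Omega'$ be the set where the limits hold for $a$ and for all rational matrices. By \eqref{compare} and the continuity of $\fh$, they hold on $\Omega'$ for all matrices.
\end{proof}

\subsection{Changing boundary values}
The next lemma is a modular form of the extension estimate behind \cite{FM}, at the critical exponent.

\begin{lemma}\label{ext}
Let $B$ be a ball and $u\in W^{1,1}(2B,\R^N)$ with $g(|Du|)\in L^1$. There are a concentric ball $B'$ with $B\subset B'\Subset2B$ and $h\in u+W^{1,1}_0(B',\R^N)$ such that
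\[
\fint_{B'}g(|Dh|)^\kappa\dx\le C\Big(\fint_{2B}g(|Du|)\dx\Big)^\kappa,\qquad C=C(d,N,g).
\]
\end{lemma}
\begin{proof}
By Fubini's theorem, choose $B'$ so that the trace of $u$ belongs to $W^{1,1}(\partial B')$ and the norm $\phi$ of its tangential gradient satisfies $\fint_{\partial B'}g(\phi)\le C\fint_{2B}g(|Du|)$. Rescale so that $B'$ is the unit ball, and put $I=\int_{\partial B'}g(\phi)$. Define
\[
h(x)=\frac{\int_{\partial B'}k(x,y)u(y)\,\mathrm d\mathcal H^{d-1}(y)}{\int_{\partial B'}k(x,y)\,\mathrm d\mathcal H^{d-1}(y)},\qquad k(x,y)=\Big(3-\frac{|x-y|}{1-|x|}\Big)^+ .
\]
The set $\Delta(x)=\{k(x,\cdot)>0\}$ is a spherical cap centered at $x/|x|$. Its measure and the denominator above are both comparable to $(1-|x|)^{d-1}$, and $|D_xk|\le4/(1-|x|)$. The Poincar\'e inequality on caps gives
\begin{equation}\label{Dh}
|Dh(x)|\le C\fint_{\Delta(x)}\phi .
\end{equation}
So $u\mapsto h$ is bounded from $W^{1,1}(\partial B')$ to $W^{1,1}(B')$, and it sends smooth data to Lipschitz extensions of them. Hence $h$ has trace $u$.

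Let $\mathcal M$ be the maximal operator on the sphere and $\psi=g(\mathcal M\phi)$. The weak type estimate and the admissibility of $g$ yield
\[
\int\psi\le C\int_0^\infty\frac{g(t)}{t^2}\int_{\{\phi>t\}}\phi\;\mathrm dt=C\int\phi\int_0^\phi\frac{g(t)}{t^2}\,\mathrm dt\le CI .
\]
By \eqref{Dh} and Jensen's inequality, $g(|Dh((1-t)y)|)\le C\min\{\psi(y),It^{1-d}\}$ for $|y|=1$. Since
$\int_0^\infty\min\{\psi,It^{1-d}\}^\kappa\,\mathrm dt=\kappa I^{\kappa-1}\psi$,
integration in $y$ gives $\int_{B'}g(|Dh|)^\kappa\le CI^\kappa$.
\end{proof}

A single use of Lemma \ref{ext} produces an error of the order of the volume. The error becomes small if we use the lemma only on small balls along a surface.

\begin{lemma}\label{glue}
Let a cube $Q$ of side $\rho$ be divided into $n^d$ equal cubes $P$, with $n\ge n_0(d)$. Let $u\in W^{1,1}(Q,\R^N)$, let $\ell$ be affine, and let $A\ge g(1+|D\ell|)$. Suppose that
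\[
\fint_Pg(|Du|)\dx\le A,\qquad\fint_P|u-\ell|\dx\le\frac\rho n\qquad\text{for every }P .
\]
Then there are $w\in\ell+W^{1,1}_0(Q,\R^N)$ and a Borel set $S\subset\{x\in Q:\dist(x,\partial Q)\le C\rho/n\}$ such that $Dw=Du$ a.e.\ in $Q\setminus S$ and
$\int_Sg(|Dw|)^\kappa\dx\le CA^\kappa|Q|/n$. Here $C=C(d,N,g)$.
\end{lemma}
\begin{proof}
We may take $\rho=1$. Let $l=\lceil2\sqrt d\,\rceil$. Up to a null set, the layer $L=\{x\in Q: l<n\dist(x,\partial Q)<l+1\}$ is a union of at most $Cn^{d-1}$ cubes $P$. For each of them let $B_P\supset P$ be the concentric ball of radius $\sqrt d/n$, so that $2B_P\subset Q$. Split these balls into $C(d)$ families, in each of which the doubled balls are disjoint. Take the families one after another, and on each ball of the family replace the current map by the map $h$ of Lemma \ref{ext}.

Each doubled ball meets a bounded number of cubes, and conversely. By induction on the families, using the inequalities of H\"older, Jensen and Poincar\'e, the current map $\tilde u$ satisfies
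\[
\fint_Pg(|D\tilde u|)\dx\le CA,\qquad n\fint_P|\tilde u-\ell|\dx\le Cg^{-1}(A)\qquad\text{for every }P,
\]
and each inserted map satisfies $\int_{B'}g(|Dh|)^\kappa\le CA^\kappa n^{-d}$.

Let $\tilde u$ be the final map, and let $S_0$ be the union of the balls $B'$, which contains $L$. At a.e.\ point of $S_0$, $D\tilde u$ is the gradient of one of the inserted maps. Thus $\int_{S_0}g(|D\tilde u|)^\kappa\le CA^\kappa/n$. Applying \eqref{poinc} for $g^\kappa$ on the cubes of $L$, we also get $\int_Lg(n|\tilde u-\ell|)^\kappa\le CA^\kappa/n$. Now take $w=\ell+\vartheta(\tilde u-\ell)$, where $\vartheta$ passes from $0$ to $1$ across $L$ with $|D\vartheta|\le n$, and $S=S_0\cup\{\vartheta<1\}$.
\end{proof}

\subsection{The lower and upper bounds}
From now on, $\omega\in\Omega'$ and $\e_k\to0$ are fixed.

\begin{prop}\label{liminf}
We have $F'\ge\Fh$.
\end{prop}
\begin{proof}
We use the blow-up method of \cite{FMu}. Let $u_k\to u$ in $L^1$. Passing to a subsequence, we may assume that $F_{\e_k}(u_k,U)$ has a finite limit. Then $g(|Du_k|)$ is bounded in $L^1$, so $u\in W^{1,1}$. We may also assume that $f(x/\e_k,Du_k)\dx$ and $g(|Du_k|)\dx$ converge weakly$^*$ to measures $\lambda$ and $\nu$. Let $\lambda'$ and $\nu'$ be the densities of their absolutely continuous parts. It suffices to prove $\lambda'\ge\fh(Du)$ a.e.

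Fix $x_0\in U$. Let $Q_\rho$ be the cube of side $\rho$ centered at $x_0$, and put $\xi=Du(x_0)$ and $\ell(x)=u(x_0)+\xi(x-x_0)$. For a.e.\ $x_0$, as $\rho\to0$,
\[
\lambda(\overline{Q_\rho})=\lambda'(x_0)\rho^d+o(\rho^d),\qquad|\nu-\nu'(x_0)\dx|(\overline{Q_\rho})=o(\rho^d),\qquad\fint_{Q_\rho}|u-\ell|\dx=o(\rho).
\]
Set $A=\nu'(x_0)+g(1+|\xi|)$, and fix $n$. For $\rho$ small and then $k$ large, $u_k$ satisfies the hypotheses of Lemma \ref{glue} on $Q_\rho$. The map $w$ is a competitor in the cell problem. By (H2), (H3) and Lemma \ref{cell},
\[
\rho^d\fh(\xi)=\lim_k\e_k^d\mu_\xi(Q_\rho/\e_k)\le\lambda(\overline{Q_\rho})+C(\beta A^\kappa+\beta+\bar a)\rho^d/n .
\]
Divide by $\rho^d$, let $\rho\to0$, and then let $n\to\infty$. Note that $A$ does not depend on $n$.
\end{proof}

Let $F''_0(u,V)$ be defined as $F''$ on the set $V$, with the constraint $u_k\in u+W_0^{1,1}(V,\R^N)$. By a diagonal argument, $F_0''(\cdot,V)$ is $L^1$-lower semicontinuous on each class $u+W^{1,1}_0(V,\R^N)$.

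\begin{prop}\label{limsup}
If $u\in W^{1,1}(U,\R^N)$ and $G(|Du|)\in L^1(U)$, then $F''_0(u,U)\le\Fh(u)$.
\end{prop}
\begin{proof}
Let first $\ell$ be affine and let $Q$ be a cube. Divide $Q$ into $n^d$ equal cubes, and take in each an almost minimizer of $F_{\e_k}$ with boundary datum $\ell$. By Lemma \ref{cell} the total energy tends to $|Q|\fh(D\ell)$. By (H2) and the Poincar\'e inequality, the $L^1$ distance from $\ell$ is at most $C/n$ for large $k$. Hence $F''_0(\ell,Q)\le|Q|\fh(D\ell)$.

For general $u$, fix $\delta\in(0,1)$ and consider the cubes $Q\subset U$ of a grid of mesh $\rho$. Let $\ell_Q$ be the affine map with the same mean and the same mean gradient as $u$ on $Q$. Let $\vartheta_Q\in C_c^\infty(Q,[0,1])$ equal $1$ on the concentric cube $Q'$ of side $(1-\delta)\rho$, with $|D\vartheta_Q|\le C/(\delta\rho)$. Put $u^\rho=u+\sum_Q\vartheta_Q(\ell_Q-u)$ and $E_\rho=U\setminus\bigcup Q'$. Then $u^\rho\to u$ in $L^1$, and by \eqref{poinc}
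\[
\int_UG(|Du^\rho-Du|)\dx\le C_\delta\sum_Q\int_QG(|Du-(Du)_Q|)\dx\to0\qquad\text{as }\rho\to0 .
\]
Using the affine case on each $Q'$ and keeping $u^\rho$ on $E_\rho$, we find
\[
F''_0(u^\rho,U)\le\int_U\fh(Du^\rho)\dx+\int_{E_\rho}\big(G(|Du^\rho|)+\bar a\big)\dx .
\]
As $\rho\to0$, the functions $G(|Du^\rho|)$ are equi-integrable and $\limsup|E_\rho|\le d\delta|U|$. The first integral tends to $\Fh(u)$ by Vitali's theorem. We conclude by letting $\rho\to0$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpos}]
Parts (1) and (2) follow from Propositions \ref{liminf} and \ref{limsup}. For (3) we use a covering argument, in the spirit of \cite{BFMa,AMZ}. Let $\Fh(u)<\infty$, so that $g(|Du|)\in L^1$, and let $\eta\in(0,1)$.

For a.e.\ $x_0$, with $\xi=Du(x_0)$, we have $\fint_Bg(|Du-\xi|)\to0$ and $\fint_B\fh(Du)\to\fh(\xi)$ as the ball $B$ centered at $x_0$ shrinks. Apply Lemma \ref{ext} to $u-u_\xi$. We obtain arbitrarily small balls $B'$ centered at $x_0$ and maps $h\in u+W^{1,1}_0(B')$ with $\fint_{B'}g(|Dh-\xi|)^\kappa\to0$. Since $\fh$ is continuous and at most $C(1+g^\kappa)$, it follows that $\fint_{B'}\fh(Dh)\to\fh(\xi)$. By Vitali's covering theorem, almost all of $U$ is covered by disjoint balls $B_i\subset U$ carrying maps $h_i\in u+W^{1,1}_0(B_i)$ with $G(|Dh_i|)\in L^1(B_i)$ and
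\[
\int_{B_i}\fh(Dh_i)\dx\le\int_{B_i}(\fh(Du)+\eta)\dx,\qquad\|h_i-u\|_{L^1(B_i)}\le\eta|B_i| .
\]

Evaluating (H2) and (H4) at a point where $a\le\bar a$ gives $g/\beta-2\bar a\le W\le G+2\bar a$. So Proposition \ref{limsup} applies to the integrand $W$. Moreover $W_{\rm hom}\le\fh+\bar a$ by (H4). Hence there are $v_i\in h_i+W^{1,1}_0(B_i)$ with
\[
\int_{B_i}W(Dv_i)\dx\le\int_{B_i}(\fh(Du)+\bar a+2)\dx,\qquad\|v_i-h_i\|_{L^1(B_i)}\le\eta|B_i| .
\]
Fix $I\in\N$. For $i\le I$, let $u_k$ on $B_i$ be a recovery sequence for $F''_0(h_i,B_i)$. For $i>I$, let $u_k=v_i$ on $B_i$. Since $\sum_i\int_{B_i}|Dv_i|<\infty$, we have $u_k\in u+W^{1,1}_0(U)$. Furthermore $\limsup_k\|u_k-u\|_{L^1}\le2\eta|U|$, and by (H4)
\[
\limsup_kF_{\e_k}(u_k,U)\le\Fh(u)+\eta|U|+\sum_{i>I}\int_{B_i}\big(\beta W(Dv_i)+\bar a\big)\dx .
\]
Letting $I\to\infty$ and $\eta\to0$, a diagonal argument gives $F''_0(u,U)\le\Fh(u)$.
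\end{proof}

\section{Failure of periodic homogenization for an arbitrarily small gap}\label{secsmall}
We now show that, without (H4), the $\Gamma$-limit need not exist at singular maps.

\begin{thm}\label{thmsmall}
Let $d\ge2$ and $1<p<q<\infty$. There are $N=N(d,p,q)$, a periodic Carath\'eodory integrand $f\colon\R^d\times\M^{N\times d}\to[0,\infty)$ satisfying \eqref{pq}, and sequences $\e_j\to0$ and $\e_j'\to0$ with the following property. For every $U$ there is $u\in W^{1,p}(U,\R^N)$ such that
\[
F''(u)<\infty\quad\text{along }(\e_j),\qquad F'(u)=+\infty\quad\text{along }(\e'_j).
\]
In particular, the family $F_\e$ does not $\Gamma$-converge.
\end{thm}

Decreasing $q$ only strengthens the statement, so we assume $q\le\kappa p$. Fix $s\in(d/q,d/p)$ and put $\lambda=2^s$. For a scalar or vector-valued $\phi\in C^1_c(\R^d\setminus\{0\})$ and $n\ge1$, define a map with $n$ blocks of components by
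\[
S_n\phi(x)=\Big(\sum_{k\in i+n\Z}\lambda^k2^{-k}\phi(2^kx)\Big)_{i\in\Z/n\Z}.
\]
Let $\Phi$ be any finite list of such maps. Then $|\Phi(x)|\le C|x|^{1-s}$ and $|D\Phi(x)|\le C|x|^{-s}$, so $\Phi\in W^{1,p}_{\rm loc}(\R^d)$. Also $D\Phi(x/2)=\lambda\Pi D\Phi(x)$, where the orthogonal matrix $\Pi$ shifts the blocks of each map cyclically. We denote by $K_\Phi$ the closure of $D\Phi(\R^d\setminus\{0\})$. It contains $0$ and satisfies $\lambda\Pi K_\Phi=K_\Phi$.

\subsection{A rigid singularity}
We first recall how the integral of a minor can be localized in the size of the gradient. Estimates of this type are familiar from the study of Jacobians below the natural exponent; see \cite{IS}.

\begin{lemma}\label{minors}
Let $J$ be a minor of order $l\ge2$, and let $v\in W^{1,1}(\R^d,\R^l)$ have compact support. For all $t>0$,
\[
\Big|\int_{\{|Dv|\le t\}}J(Dv)\dx\Big|\le C_0t^{l-1}\int_{\{|Dv|>t\}}|Dv|\dx,\qquad C_0=C_0(d).
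\]
\end{lemma}
\begin{proof}
The set $E$ where the maximal function of $|Dv|$ exceeds $2t$ is bounded, and $|E|\le Ct^{-1}\int_{\{|Dv|>t\}}|Dv|$. By Lipschitz truncation \cite{AF}, $v$ agrees a.e.\ outside $E$ with a $Ct$-Lipschitz map $v_t$. This map has compact support, so $\int J(Dv_t)=0$. The functions $J(Dv_t)$ and $J(Dv)1_{\{|Dv|\le t\}}$ are bounded by $Ct^l$ and agree a.e.\ outside $E\cup\{|Dv|>t\}$.
\end{proof}

\begin{lemma}\label{coerc}
There is a map $\Phi^0=S_m\phi$ with $|D\Phi^0(x)|\ge c|x|^{-s}$ such that $K^0=K_{\Phi^0}$ has the following property. For $r\in\{p,q\}$ and every compactly supported $v\in W^{1,r}(\R^d,\R^{md})$,
\begin{equation}\label{meancoerc}
\int_{\R^d}|Dv|^r\dx\le C_1\int_{\R^d}\dist^r(Dv,K^0)\dx .
\end{equation}
\end{lemma}
\begin{proof}
\noindent{Step 1: \sl the profile.} Let $h$ be the convolution of $2d+1$ copies of $1_{[0,1]}$. It is positive on $(0,2d+1)$, and near each endpoint it is a multiple of the $2d$-th power of the distance to that endpoint. Hence $h^{1/d}\in C^1_c(\R)$. Writing $\tau=-\log_2|x|$, set $\phi(x)=h(\tau)^{1/d}x/|x|$. Then $\det D\phi(x)=-h'(\tau)|x|^{-d}/(d\log2)$, and therefore
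\[
\Theta_r(x):=\sum_{k\in\Z}\lambda^{rk}\det D\phi(2^kx)=-\frac{|x|^{-d}}{d\log2}\,\frac{\mathrm d}{\mathrm d\tau}\sum_{k\in\Z}2^{(sr-d)k}h(\tau-k).
\]
The last sum is the convolution of a probability density with the piecewise affine interpolation of a strictly monotone sequence. Since $sp<d<sq$, we get $\Theta_q<0<\Theta_p$. On the annulus $A=\{\frac12\le|x|\le1\}$, only the indices $k\in I=\{-2d,\dots,0\}$ contribute. For $m>2d$ they lie in different blocks. So $D\Phi^0\ne0$ on $A$, and $|D\Phi^0(x)|\ge c|x|^{-s}$ by scaling. In particular $K^0=D\Phi^0(\R^d\setminus\{0\})\cup\{0\}$.

\medskip\noindent{Step 2: \sl a localized determinant.} For $0<t<L$ and $\zeta\in\M^{d\times d}$ consider
\[
\pm\det\zeta\;1_{\{t<|\zeta|\le L\}}+C_0|\zeta|\big(t^{d-1}1_{\{|\zeta|>t\}}+L^{d-1}1_{\{|\zeta|>L\}}\big),
\]
with the sign $+$ if $r=q$ and $-$ if $r=p$. Let $\psi$ be the average of this function over $t\in(t_0,2t_0)$ and $L\in(L_0,2L_0)$, where $L_0=\sup|D\phi|$ and $t_0$ is small. Then $\psi$ is continuous, vanishes for $|\zeta|\le t_0$, and satisfies $|\psi(\zeta)|\le C|\zeta|$. Moreover $|\psi(\zeta)\mp\det\zeta|\le Ct_0^{d-1}$ for $|\zeta|\le L_0$. By Lemma \ref{minors}, $\int\psi(Dw)\ge0$ for all compactly supported $w\in W^{1,1}(\R^d,\R^d)$.

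\medskip\noindent{Step 3: \sl summing over the scales.} For $\xi=(\xi_i)_{i\in\Z/m\Z}$ with $\xi_i\in\M^{d\times d}$, define
\[
\Psi(\xi)=\sum_{k\in\Z}\lambda^{rk}\psi(\lambda^{-k}\xi_{k\bmod m}).
\]
Since $r>1$, the series converges locally uniformly, and the sum of the absolute values of its terms is at most $C|\xi|^r$. Thus $\Psi$ is continuous, $\Psi(\lambda\Pi\xi)=\lambda^r\Psi(\xi)$, and $\int\Psi(Dv)\ge0$ for compactly supported $v\in W^{1,r}$. For $x\in A$,
\[
\Psi(D\Phi^0(x))=\sum_{k\in I}\lambda^{rk}\sum_{l\in m\Z}\lambda^{rl}\psi\big(\lambda^{-l}D\phi(2^kx)\big).
\]
The terms with $l=0$ add up to $-|\Theta_r(x)|+O(t_0^{d-1})$. Those with $l>0$ vanish if $\lambda^{-m}L_0\le t_0$. Those with $l<0$ add up to $O(\lambda^{-(r-1)m})$. Choosing $t_0$ small and then $m$ large, we obtain $\Psi<0$ on $K^0\setminus\{0\}$ for both values of $r$. By compactness of $\{1\le|\xi|\le\lambda\}$ and scaling, $\Psi(\xi)+c|\xi|^r\le C\dist^r(\xi,K^0)$ for all $\xi$. Integration gives \eqref{meancoerc}.
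\end{proof}

Put $\delta=1/(2C_1)$ and
\[
W_0(\xi)=\big(\dist^q(\xi,K^0)-\delta|\xi|^q\big)^+ .
\]
For $r=q$, \eqref{meancoerc} becomes $\int|Dv|^q\le2C_1\int W_0(Dv)$. Let $v\in W^{1,q}(2B)$, and apply this to the product of $v$ with a cut-off function between concentric balls $B_\rho\Subset B_R\subset 2B$. Since $W_0\le|\cdot|^q$, we get
\[
\int_{B_\rho}|Dv|^q\le C\int_{B_R\setminus B_\rho}|Dv|^q+C\int_{2B}\Big(W_0(Dv)+\frac{|v|^q}{(R-\rho)^q}\Big).
\]
Hole filling and the iteration lemma \cite[Lemma 6.1]{Gi} then give
\begin{equation}\label{cacc}
\int_B|Dv|^q\dx\le C(B)\int_{2B}\big(W_0(Dv)+|v|^q\big)\dx\qquad\text{for all }v\in W^{1,q}(2B,\R^{md}).
\end{equation}
This is only an a priori estimate: $W_0(D\Phi^0)=0$, but $D\Phi^0\notin L^q$ near the origin.

The next lemma adds components to $\Phi^0$ so that even singular microstructures cannot move the average gradient far from $K^0$. Its proof uses the commutation relations of compensated compactness \cite{Ta}. A superscript $0$ denotes the components, or the rows, which correspond to $\Phi^0$.

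\begin{lemma}\label{hull}
There are $\Phi=(\Phi^0,S_n\phi_1,\dots,S_n\phi_n)$ and $C>0$ such that, with $K=K_\Phi$ and $Q=(0,1)^d$,
\[
W_0(\xi^0)\le C\int_Q\dist^q(Dv,K)\dx\qquad\text{for all $\xi$ and all }v\in u_\xi+W^{1,p}_0(Q).
\]
\end{lemma}
\begin{proof}
Let $(\phi_i)$ be a sequence of scalar functions which is dense in $C_c^\infty(\R^d\setminus\{0\})$ for the $C^1$ norm. Suppose that the claim fails for each of the corresponding maps $\Phi_n$. Using the invariance under $\lambda\Pi$, we find $\xi_n$ and $v_n\in u_{\xi_n}+W^{1,p}_0(Q)$ with
\begin{equation}\label{contra}
1\le|\xi_n^0|\le\lambda,\qquad\dist^q(\xi_n^0,K^0)\ge\delta,\qquad\int_Q\dist^q(Dv_n,K_{\Phi_n})\dx\to0 .
\end{equation}
Choose measurable $X_n\colon Q\to\R^d\setminus\{0\}$ with $\|Dv_n-D\Phi_n(X_n)\|_{L^q}\to0$. Apply \eqref{meancoerc} with $r=p$ to $v_n^0-u_{\xi_n^0}$, extended by zero. It shows that $Dv_n^0$ is bounded in $L^p$, whence
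\begin{equation}\label{moment}
\sup_n\int_Q|X_n|^{-sp}\dx<\infty .
\end{equation}
Along a subsequence, the laws of $X_n$ converge vaguely on $\R^d\setminus\{0\}$ to a measure $\mu$ of mass at most $1$. By \eqref{moment} and the bound $|D\Phi^0(x)|\le C|x|^{-s}$,
\begin{equation}\label{bary}
\xi_n^0=\int_QDv_n^0\dx\to\int D\Phi^0\,\mathrm d\mu .
\end{equation}

Write $T\phi=\int D\phi\,\mathrm d\mu\in\R^d$. We claim that
\begin{equation}\label{comm}
\int D\phi\wedge D\phi'\,\mathrm d\mu=T\phi\wedge T\phi'\qquad\text{for all }\phi,\phi'\in C_c^\infty(\R^d\setminus\{0\}).
\end{equation}
By density we may take $\phi$ and $\phi'$ from the sequence $(\phi_i)$. The gradient of the block of index $0$ of $S_n\phi$ differs from $D\phi$ by at most $C_\phi|x|^{-s}$, and only where $|x|\le C_\phi2^{-n}$ or $|x|\ge2^n/C_\phi$. Let $w_n$ be the pair of components of $v_n$ which correspond to these blocks of $S_n\phi$ and $S_n\phi'$. By \eqref{moment}, $Dw_n-(D\phi,D\phi')(X_n)\to0$ in $L^1(Q)$. In particular, the boundary gradient $\zeta_n$ of $w_n$ tends to $(T\phi,T\phi')$. The fields $G_n=(D\phi,D\phi')(X_n)-\zeta_n$ are uniformly bounded. Apply Lemma \ref{minors} to $w_n-u_{\zeta_n}$, extended by zero, with a fixed $t>2\sup_n\|G_n\|_\infty$. The right-hand side tends to zero, and it follows that $\int_QJ(G_n)\to0$ for every minor $J$ of order two. Expanding the quadratic form $J$ gives \eqref{comm}.

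We deduce that $\mu$ is zero or a Dirac mass. Suppose first that the range of $T$ lies in a line. Then $\partial_e\mu=0$ in $\R^d\setminus\{0\}$ for some $e\ne0$. Every point of this set has a neighbourhood which can be translated to infinity along $e$ or $-e$ without meeting the origin. Since $\mu$ is finite, $\mu=0$.

Otherwise $T\phi\wedge T\phi'\ne0$ for some $\phi,\phi'$. By partitions of unity, there are such pairs whose supports are arbitrarily small and lie in a fixed compact subset of $\R^d\setminus\{0\}$. By \eqref{comm} the two supports intersect, so along a sequence they shrink to one point $x_0\ne0$. If $\phi''$ vanishes near $x_0$, then \eqref{comm} shows that $T\phi''$ is parallel to two independent vectors, so $T\phi''=0$. Thus $\mu$ is a multiple of the Lebesgue measure on the connected set $\R^d\setminus\{0,x_0\}$, and being finite it vanishes there. Hence $\mu=c\,\delta_{x_0}$, and \eqref{comm} gives $c=c^2$.

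In all cases the limit in \eqref{bary} belongs to $K^0$. This contradicts \eqref{contra}.
\end{proof}

Fix this map $\Phi$, with values in $\R^{N_1}$, and put $W(\xi)=|\xi|^p+\dist^q(\xi,K)$. By Lemma \ref{hull}, $W_0(\xi^0)\le CW_{\rm hom}(\xi)$. Part (1) of Theorem \ref{thmpos}, applied to $W$, gives for every ball $B$
\begin{equation}\label{lsc}
\int_BW_0(Dv^0)\dx\le C\liminf_k\int_BW(Dv_k)\dx\qquad\text{if }v_k,v\in W^{1,1}(B)\text{ and }v_k\to v\text{ in }L^1(B).
\end{equation}
We combine \eqref{cacc} and \eqref{lsc} in the next lemma. The essential point is that $E'$ does not depend on $L$.

\begin{lemma}\label{compact}
For every ball $B$ and every $E\ge1$ there is $E'$ with the following property. For all $L,\eta>0$ there is $\e_0>0$ such that, if $v\in W^{1,q}(4B,\R^{N_1})$ and $v^\sharp\in W^{1,p}(4B,\R^{N_1})$ satisfy
\[
\|v\|_{W^{1,p}(4B)}\le E,\quad\int_{4B}W(Dv^\sharp)\dx\le E,\quad\|v-v^\sharp\|_{L^1(4B)}\le\e_0E,\quad\int_{4B}\dist^q(Dv,K)\dx\le L,
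\]
then $\|v^0-w\|_{L^1(B)}\le\eta$ for some $w$ with $\|w\|_{W^{1,q}(B)}\le E'$.
\end{lemma}
\begin{proof}
Let $v_k,v_k^\sharp$ satisfy the four bounds with $\e_0=1/k$. By the Sobolev embedding, $v_k$ is bounded in $L^q(4B)$ in terms of $B$ and $E$. A subsequence of $v_k$ converges in $L^1$ to some $v$, and $v_k^\sharp\to v$ as well. By \eqref{cacc} and the last bound, $v_k^0$ is bounded in $W^{1,q}(2B)$. Hence $v^0\in W^{1,q}(2B)$, so \eqref{cacc} applies to $v^0$ itself. Together with \eqref{lsc} for $v_k^\sharp$, it gives $\|v^0\|_{W^{1,q}(B)}\le E'$, where $E'$ depends only on $B$ and $E$. With this $E'$, the lemma follows by contradiction.
\end{proof}

\subsection{The periodic medium}
Let $P=(-\frac13,\frac13)^d$. The open sets $O_c=c+\Z^d+P$, $c\in\{0,\frac12\}^d$, cover $\R^d$; we call their components \emph{cells}. Let $\chi\in C_c^\infty((-\frac16,\frac16)^d)$ equal $1$ near the origin. Its support does not meet $O_c$ for $c\ne0$. The map $\tilde\Phi=(1-\chi)\Phi$ is of class $C^1$, and $|D\tilde\Phi(y)|\le C(1+|y|)^{-s}$.

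Let $\e_1,\e_2,\dots$ be negative powers of $2^{mn}$, to be chosen later, such that the numbers $t_j=\e_j^{-s}$ satisfy $t_{j+1}\ge3t_j$. By self-similarity,
\[
\Phi(\e_jy)=\e_jt_j\Phi(y),\qquad t_jK=K .
\]
Fix $M$ as in Lemma \ref{rigid} and consider the closed sets
\[
Z=\{(\xi,\tau M):\xi\in K,\ \tau\le-|\xi|\},\qquad Z_0(z+y)=Z\cup\{t_j(D\tilde\Phi(y),M):j\ge1\},
\]
where $z\in\Z^d$ and $y\in P$. For $c\ne0$ let $Z_c(x)=Z$. We take $N=N_1+2^{d+1}$ and write maps as $u=(v,(w_c)_c)$, with $v$ valued in $\R^{N_1}$ and $w_c$ in $\R^2$. Accordingly, matrices are written as $\Xi=(\xi,(\eta_c)_c)$. Define
\begin{equation}\label{fsmall}
f(x,\Xi)=|\Xi|^p+\sum_c1_{O_c}(x)\dist^q\big((\xi,\eta_c),Z_c(x)\big).
\end{equation}
This is a periodic Carath\'eodory integrand, and it satisfies \eqref{pq} because $0\in Z$. The auxiliary maps $w_c$ forbid singularities inside a cell. They also force each cell to choose between the constraint $Dv\in K$ and one of the smooth cores $t_j\tilde\Phi$.

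\begin{lemma}\label{structure}
Let $B$ be a ball with $5B\subset U$, let $\e\sqrt d$ be smaller than its radius, and let $u=(v,(w_c)_c)$ have finite energy $\mathcal E=F_\e(u,U)$. Then $v\in W^{1,q}(4B)$, and there is $v^\sharp\in W^{1,p}(4B)$ with
\[
\int_{4B}\big(W(Dv^\sharp)+\e^{-p}|v^\sharp-v|^p\big)\dx\le C\mathcal E .
\]
If $\e^dt_{j+1}^p>C\mathcal E$, then also $\int_{4B}\dist^q(Dv,K)\dx\le C\mathcal E+Ct_j^q|B|$. The constant $C$ does not depend on $B$, $\e$ or the sequence $(t_j)$.
\end{lemma}
\begin{proof}
Rescale to $\e=1$. All cells which meet $4B$ lie in $5B$. Consider one of them, translated to $P$, and let $e$ be the energy in it. Let $(\hat\xi,\tau M)$ be a measurable nearest point to $(Dv,Dw_c)$ in $Z_c$. Then
\[
\|Dv-\hat\xi\|_{L^q(P)}^q\le e,\qquad|\hat\xi|\le C|\tau|,\qquad\|\tau-\tau_P\|^q_{L^q(P)}\le Ce,
\]
the last bound by Lemma \ref{rigid}. So $Dv\in L^q$ on each cell, which proves the first claim.

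On $O_c$ with $c\ne0$ we have $\dist^q(Dv,K)\le f(x,Du)$ pointwise. It remains to consider the cells of $O_0$. There $\tau$ takes values in $(-\infty,0]\cup\{t_1,t_2,\dots\}$. Let $t$ be a point of this set nearest to $\tau_P$, so that $\|\tau-t\|_{L^q}^q\le Ce$.

Suppose $t\le0$. Where $\tau\le0$ we have $\hat\xi\in K$, and elsewhere $|\hat\xi|\le C|\tau-t|$. Hence $\int_P\dist^q(Dv,K)\le Ce$, and we leave $v$ unchanged in this cell.

Suppose $t=t_i$. Where $\tau=t$ we have $\hat\xi=tD\tilde\Phi$, and elsewhere $|\tau|+t\le2|\tau-t|$. Hence
\begin{equation}\label{core}
\int_P|Dv-t_iD\tilde\Phi|^q\,\mathrm dy\le Ce .
\end{equation}
Moreover $1\le t_i\le C(\|Dw_0\|_{L^p}+e^{1/q})\le C(e^{1/p}+e^{1/q})$, which implies $t_i^p\le Ce$. In this cell we put the singularity back by setting $v^\sharp=v+t_i\chi\Phi$. Then $Dv^\sharp-t_iD\Phi=Dv-t_iD\tilde\Phi$ and $t_iD\Phi\in K$. Therefore $\int_P(W(Dv^\sharp)+|v^\sharp-v|^p)\le Ce$.

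Summing over the cells and scaling back proves the estimate for $v^\sharp$. If $\e^dt_{j+1}^p>C\mathcal E$, only indices $i\le j$ occur, and \eqref{core} gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsmall}]
Enumerate the pairs $(B,E)$, where $B$ is a ball with rational center and radius and $E$ is a positive integer. Start with $\e_1=2^{-mn}$. Given $\e_j$, choose $\e_j'\le1/j$ smaller than the number $\e_0$ of Lemma \ref{compact} for the first $j$ pairs, with $L=jt_j^q$ and $\eta=1/j$. Then choose $\e_{j+1}$ so that $t_{j+1}\ge3t_j$ and $(\e_j')^dt_{j+1}^p\ge j$. This completes the definition \eqref{fsmall} of $f$.

Given $U$, take a rational ball $B$ with $5B\subset U$, and let $x_*$ be its center. Set $u=(\Phi(\cdot-x_*),0)$.

\medskip\noindent{Step 1: \sl the sequence $(\e_j)$.} Choose $x_j\in\e_j\Z^d$ with $x_j\to x_*$, and $\vartheta\in C_c^\infty((-\frac12,\frac12)^d,\R^2)$ with $D\vartheta=M$ on $P$. With $y=(x-x_j)/\e_j$, define $u_j=(v,(w_c)_c)$ by
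\[
v(x)=\e_jt_j\tilde\Phi(y),\qquad w_c(x)=-\e_jt_j\sum_{z\in c+\Z^d}\Big(\sup_{z+P}|D\tilde\Phi|\Big)\vartheta(y-z),
\]
except that in $w_0$ the term with $z=0$ is replaced by $+\e_jt_j\vartheta(y)$. In the cell $\{y\in P\}$ we have $(Dv,Dw_0)=t_j(D\tilde\Phi(y),M)$. In every other cell, $Dv=t_jD\Phi(y)\in K$ and $(Dv,Dw_c)\in Z$. So all the distances in \eqref{fsmall} vanish. Furthermore $|Du_j|\le Ct_j(1+|y|)^{-s}\le C|x-x_j|^{-s}$. As $sp<d$, the energies $F_{\e_j}(u_j,U)$ are bounded. Finally $u_j\to u$ in $L^1$, because $v=(1-\chi(y))\Phi(x-x_j)$ and $|w_c|\le C\e_j|x-x_j|^{-s}$. Hence $F''(u)<\infty$.

\medskip\noindent{Step 2: \sl the sequence $(\e_j')$.} Suppose that $u_j\to u$ in $L^1$ and that $F_{\e_j'}(u_j,U)$ is bounded along a subsequence. Let $v_j$ be the first group of components of $u_j$. By Lemma \ref{structure} and the choice of $t_{j+1}$, there is an integer $E$ such that, for large $j$ in the subsequence, $v_j$ and $v_j^\sharp$ satisfy the hypotheses of Lemma \ref{compact} with $L=jt_j^q$ and $\eta=1/j$. So $v_j^0$ is within $1/j$, in $L^1(B)$, of a fixed bounded subset of $W^{1,q}(B)$. It follows that $\Phi^0(\cdot-x_*)\in W^{1,q}(B)$. This is false, because $|D\Phi^0(x)|\ge c|x|^{-s}$ and $sq>d$. Hence $F'(u)=+\infty$.
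\end{proof}

\begin{rem}
The map $u$ belongs to $W^{1,r}$ for all $r<d/s$, and $d/s$ can be arbitrarily close to $q$. So for $p<q\le\kappa p$ the space $W^{1,q}$ in part (2) of Theorem \ref{thmpos} cannot be replaced by $W^{1,r}$ with $r<q$. The number $N$ comes from a compactness argument, and we have no explicit bound for it.
\end{rem}

\section{Failure on piecewise affine maps above the critical exponent}\label{seclarge}
In this section we show that the exponent $\kappa$ in (H3) is optimal, and that above it both the existence and the locality of the limit are lost.

\begin{thm}\label{thmlarge}
Let $d,N\ge2$, $p>1$ and $q>pd/(d-1)$. There is a periodic integrand $f$ satisfying \eqref{pq}, quasiconvex in $\xi$ and constant in $x$ on each of finitely many boxes which partition the unit cell, such that for every $U$:
\begin{enumerate}
\item there is a piecewise affine map $u$ such that $F''(u)$ along one sequence $\e_k\to0$ is strictly smaller than $F'(u)$ along another;
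\item there are no sequence $\e_k\to0$ and Borel function $\varphi\colon U\times\M^{N\times d}\to[0,+\infty]$ such that $F'(u)=F''(u)=\int_U\varphi(x,Du)\dx$ for all piecewise affine $u$.
\end{enumerate}
\end{thm}

We construct $f$ with period $2$; the statement follows on replacing $x$ by $2x$. The medium will reproduce cheaply the sawtooth functions
\[
\sigma_j(t)=\dist(t,2^{j+1}\Z),\qquad j\ge0,
\]
but not those whose teeth have length $\frac23\,2^j$. Note that the mean slope of $\sigma_j$ on any dyadic interval $[2^nl,2^n(l+1)]$ is $-1$, $0$ or $1$. In this section, $\equiv$ denotes congruence modulo $2$ in $\Z^d$, $\one=(1,\dots,1)$ and $\mathcal V=\{-1,0,1\}^d\setminus\{0\}$.

\subsection{A hierarchical tiling}
Fix $j\ge0$. The \emph{rank} $r$ of a point $y\in\Z^d\setminus\{0\}$ is the largest integer with $y\in2^r\Z^d$. Its \emph{class} is $c=2^{-r}y\bmod2$. Let $\mu^-$ and $\mu^+$ be the mean slopes of $\sigma_j$ on $[y_1-2^r,y_1]$ and $[y_1,y_1+2^r]$, and let $\mu=(\mu^-+\mu^+)/2$. We call $\chi(y)=(r,c,\mu^-,\mu^+)$ the \emph{card} of $y$.

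Let $0<y_1<y_2$ and $v\in\mathcal V$. The line $y+\Z v$ misses the origin. Its \emph{height} $n_v(y)$ is the largest rank of its points; it equals the rank of $y-v_iy_iv$ for any $i$ with $v_i\ne0$. For $n\le n_v(y)$, the points of rank at least $n$ occur on the line exactly every $2^n$ steps. Let $\out_v(y)$ be the card of the first point of rank $n_v(y)$ in the sequence $y,y-v,y-2v,\dots$, and let $\inn_v(y)$ be defined in the same way from $y-v,y-2v,\dots$ Thus $\out_v(y)=\inn_v(y+v)$. The \emph{tile} of $y$ is the list of cards
\[
T^j(y)=\big(\chi(y),(\inn_v(y),\out_v(y))_{v\in\mathcal V}\big).
\]
Every tile has the following properties.
\begin{enumerate}
\item[(T1)] The cards $\inn_v$ and $\out_v$ have rank $n_v=n_{-v}\ge r$, and $n_v>r$ if and only if $v\equiv c$. If $n_v>r$, then $\out_v=\inn_v$. If $n_v=r$, then $\out_v=\chi$.
\item[(T2)] $\min\{n_{e_1+e_2},n_{e_1-e_2}\}\le r+1$.
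\item[(T3)] If $n_v=r$, then $\inn_v$ has class $c+v$. If also $v_1=0$, it has the same slopes $\mu^\pm$ as $\chi$.
\item[(T4)] If $v=\pm e_1$ and $n_v=r+1$, then the slope $\mu^\pm$ of $\inn_v$, with the same sign, equals $\mu$.
\item[(T5)] If $c_1=1$, then $\mu\in\{-1,0,1\}$.
\end{enumerate}
Indeed, $y+2^rlv$ has rank greater than $r$ exactly when $c+lv\equiv0$, which gives (T1). If both heights in (T2) are at least $n$, then $2^n$ divides $y_1\pm y_2$ and $y_3,\dots,y_d$, so $r\ge n-1$. In (T3) and (T4) we have $\inn_v=\chi(y-2^rv)$. In (T5), the interval $[y_1-2^r,y_1+2^r]$ is dyadic.

A \emph{tiling} of a cube of $\Z^d$ assigns to each site $z$ a tile $T^j(y)$ with $y\equiv z$, where $j$ and $y$ may depend on $z$. From now on $r(z)$, $c(z)$, $n_v(z)$, $\mu(z)$ and so on are read from the tile at $z$. In particular, $r(z)\ge1$ if and only if $z\equiv0$. A \emph{defect} is a pair of sites $z,z+v$ with $\out_v(z)\ne\inn_v(z+v)$. Its \emph{level} is the larger of the ranks of these two cards.

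\begin{prop}\label{tiling}
There are $c_0,C>0$, depending only on $d$, with the following property. Let $n\ge1$, let a tiling of $\{z:|z-z_*|_\infty\le2^{n+4}\}$ be given, and suppose that
\[
\eta:=2^{-nd}\sum_{\rm defects}2^{d\cdot{\rm level}}\le c_0 .
\]
Then there are cubes $P_1=a+[0,2^n)^d$ and $P_2=P_1+2^ne_1$, with $a\in2\Z^d$, contained in $\{|x-z_*|_\infty\le2^{n+2}\}$, such that the average of $\mu(z)$ over the sites $z\equiv\one$ of each $P_i$ is within $C\eta$ of an integer.
\end{prop}
\begin{proof}
Call a cube \emph{$k$-clean} if it contains no defect of level at least $k$. By (T1), in a $k$-clean cube a height $n_v\ge k$ is constant along the line of direction $v$. Also by (T1), we have the \emph{crossing rule}: if $n_v(z),n_w(z)\ge k$ and $v\not\equiv w$, then $r(z)\ge k$.

\medskip\noindent{Step 1: \sl spreading.} Let $B$ be a $k$-clean cube of side at least $2L$, containing two sites $z$ and $z+Le_i$ of rank at least $k$. Then all sites of $(z+L\Z^d)\cap B$ have rank at least $k$.

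Indeed, consider a two-dimensional square of this grid in which two adjacent vertices have rank at least $k$. Each of the other two vertices is joined to them by a side and a diagonal, so it has rank at least $k$ by the crossing rule. Any two edges of the grid in $B$ are connected by a chain of such squares.

\medskip\noindent{Step 2: \sl halving.} If in addition $k\ge1$ and $B$ is $(k-1)$-clean, then $L$ is even and all sites of $(z+\frac L2\Z^d)\cap B$ have rank at least $k-1$.

The number $L$ is even because $z\equiv z+Le_i\equiv0$. Take a square of the grid in $B$ with vertices $a+\{0,L\}e_1+\{0,L\}e_2$. Its center has rank at least $k-1$ by (T2). The same then holds for $a+\frac L2e_1$ by the crossing rule, and Step 1 applies.

\medskip\noindent{Step 3: \sl good sites.} Let $B_k(x)=\{z:|z-x|_\infty\le2^{k+2}\}$. A site $x$ with $|x-z_*|_\infty\le2^{n+3}$ is \emph{good} if $B_k(x)$ is $(k-1)$-clean for $k=0,\dots,n$, and \emph{bad} otherwise. A bad site is within distance $2^{l+3}$ of a defect of some level $l$. So there are at most $C\eta2^{nd}$ bad sites.

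Let $x$ be good and $k\le n$. A coset $\Gamma$ of $2^k\Z^d$ is a \emph{$k$-grid at $x$} if all sites of $\Gamma\cap B_k(x)$ have rank at least $k$. We record three facts.
\begin{enumerate}
\item[(a)] If $\Gamma$ is a $k$-grid at $x$ and $0\le l\le k$, then $\Gamma+2^l\Z^d$ is an $l$-grid at $x$.
\item[(b)] Two sites $z,z+Lv\in B_k(x)$ with $v\in\mathcal V$ and $0<L<2^k$ cannot both have rank at least $k$.
\item[(c)] If $z,z+Lv\in B_k(x)$, $0<L\le2^k$, $r(z)=k$ and $v\not\equiv c(z)$, then $\inn_v(z+Lv)=\chi(z)$.
\end{enumerate}
Fact (a) follows from Step 2. In (b) we may assume that $v$ is parallel to an axis: otherwise choose $i$ with $v_i\ne0$, and note that $z+Lv_ie_i$ has rank at least $k$ by the crossing rule for the directions $e_i$ and $v-v_ie_i$. Steps 1 and 2, applied successively in $B_k(x),\dots,B_1(x)$, then show that $2^k$ divides $L$, which is impossible. In (c), (T1) gives $n_v(z)=k$ and $\out_v(z)=\chi(z)$. The intermediate sites have rank less than $k$ by (b), so by (T1) they pass this card on unchanged.

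\medskip\noindent{Step 4: \sl doubling.} If $x$ is good and $k<n$, every $k$-grid $\Gamma$ at $x$ contains a $(k+1)$-grid at $x$.

By (c) and (T3), if $z,z+2^kv\in\Gamma\cap B_k(x)$, $r(z)=k$ and $v\not\equiv c(z)$, then $z+2^kv$ has rank $k$ and class $c(z)+v$. By (b) at level $k+1$, some $z\in\Gamma$ with $|z-x|_\infty\le2^k$ has rank exactly $k$. If $c(z)\not\equiv e_1+e_2$, we make the move above with $v\equiv c(z)+e_1+e_2$. In either case we find $b\in\Gamma$ of rank $k$ and class $e_1+e_2$, with $|b-x|_\infty\le2^{k+1}$. The sites $b\pm2^ke_1$ then have rank $k$ and class $e_2$, so $n_{e_2}>k$ there. Likewise $n_{e_1}>k$ at $b+2^ke_2$. By the crossing rule, the two sites $b+2^k(e_2\pm e_1)$ have rank at least $k+1$. Step 1 in $B_{k+1}(x)$ gives the claim.

Since $\Z^d$ is a $0$-grid, there is an $n$-grid at every good site.

\medskip\noindent{Step 5: \sl a mean value property.} Let $x$ be good, let $k<n$, and let $\Gamma$ be a $(k+1)$-grid at $x$. Let $P=a+[0,2^{k+1})^d$, with $a\in\Gamma$, contain $x$, and let $z_P=a+2^k\one$ be its center. Then $\mu(z_P)$ is an integer. If $k\ge1$, it is the average of $\mu$ over the centers of the $2^d$ dyadic children of $P$.

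By (a) and (b), $r(z_P)=k$. Since $n_\one(z_P)=n_\one(a)>k$, we have $c(z_P)\equiv\one$, and (T5) gives the first claim. Let $k\ge1$, so that all sites of $\overline P$ lie in $B_{k-1}(x)$. For $\varsigma\in\{-1,1\}^d$ put
\[
z'=z_P+2^{k-1}\varsigma_1e_1,\qquad v=\varsigma-\varsigma_1e_1,\qquad z''=z'+2^{k-1}v .
\]
The sites $z''$ are the centers of the children. By (a) and (b), $r(z')=k-1$. By (c), $\inn_{\varsigma_1e_1}(z')=\chi(z_P)$. Hence $c(z')\equiv e_1$ by (T1), and $\mu(z')=\mu^{\pm}(z_P)$ by (T4), where $\pm$ is the sign of $\varsigma_1$. By (c) at level $k-1$, $\inn_v(z'')=\chi(z')$. By (a) and (T1) we get $r(z'')=k-1=n_v(z'')$, so (T3) gives $\mu(z'')=\mu(z')$. Averaging over $\varsigma$ proves the second claim.

\medskip\noindent{Step 6: \sl conclusion.} If $c_0$ is small, there are fewer than $2^{nd}$ bad sites. Choose a good $x_0$ with $|x_0-z_*|_\infty\le2^n$ and an $n$-grid $\Gamma$ at $x_0$. Let $P_1=a+[0,2^n)^d$, with $a\in\Gamma$, contain $x_0$. The vertices of $P_1$ and $P_2$ lie in $B_n(x_0)$, so they have rank at least $n$; in particular $a\equiv0$. By Step 1, $\Gamma$ is an $n$-grid at every good site of $P_1\cup P_2$. Each $P_i$ contains a good site, so $\mu(z_{P_i})$ is an integer.

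Subdivide $P_i$ dyadically, stopping at cubes which have side $2$ or contain no good site. By (a) and Step 5, $|P_i|\mu(z_{P_i})=\sum|P|\mu(z_P)$, where the sum is over the final cubes. The centers of the dyadic cubes of side $2$ are exactly the sites $z\equiv\one$. The larger final cubes have total volume at most $C\eta2^{nd}$. Since $|\mu|\le1$, the proposition follows.
\end{proof}

\subsection{Encoding tiles in a scalar function}
Let $\lambda=2^{d/q}$. Apart from its rank, a card takes finitely many values $l$. We identify a card of rank $r$ with the vector $\lambda^r\mathbf e_l$, where $(\mathbf e_l)$ is an orthonormal basis. Two different cards, of ranks $r$ and $r'$, are then at distance at least $(1-\lambda^{-1})\lambda^{\max\{r,r'\}}$. For $y$ in $Y=\{y\in\Z^d:10\le y_1\le y_2-10\}$, the \emph{pattern}
\[
\pi^j(y)=\big(T^j(y+w)\big)_{w\in\{-1,0,1\}^d}
\]
becomes a vector of some $\R^m$, $m=m(d)$. Its entries lie in $S=\{0\}\cup\{\pm\lambda^k:k\in\Z\}$, and
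\begin{equation}\label{size}
1\le|\pi^j(y)|\le C\sum_{|w|_\infty\le1}\sum_{v\in\mathcal V}\lambda^{n_v(y+w)} .
\end{equation}

The set $D=S-S$ satisfies $\lambda D=D$. It is closed, because $S$ is closed and $|t-t'|\ge(1-\lambda^{-1})\max\{|t|,|t'|\}$ for distinct $t,t'\in S$. Choose vectors $\theta_c\in\R^m$, $c\in(\Z/2\Z)^d$, whose entries, together with $1$, are linearly independent over the countable field $\Q(\lambda)$. Then
\begin{equation}\label{hash}
|t_0|+\sum_c|t_c|\le C\Big|t_0+\sum_c\theta_c\cdot t_c\Big|\qquad\text{for every scalar $t_0\in D$ and all vectors }t_c\in D^m .
\end{equation}
Indeed, by scaling we may restrict to the compact set where the left-hand side lies in $[1,\lambda]$, and there the right-hand side does not vanish.

Write $\theta_y$ for $\theta_{y\bmod2}$, and set
\[
H^j(y)=\sigma_j(y_1)+\theta_y\cdot\pi^j(y),\qquad y\in Y .
\]
For an edge $b=(z,z+e_i)$ of $\Z^d$, the set of admissible increments is
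\[
\mathcal I_b=\{H^j(y+e_i)-H^j(y):\ j\ge0,\ y\equiv z,\ y\in Y,\ y+e_i\in Y\}.
\]
There are finitely many patterns of bounded norm, so $\mathcal I_b$ is locally finite by \eqref{hash}.

\begin{lemma}\label{decode}
Let $h$ be a real function on the sites within sup-distance $3$ of a lattice cube $R$. For $b=(z,z+e_i)$ let $\delta_b=\dist(h(z+e_i)-h(z),\mathcal I_b)$. Let $\delta(z)$ be the sum of $\delta_b$ over the edges whose endpoints are within sup-distance $2$ of $z$. Then there are a tiling of $R$ and a function $\psi$ on $R$ such that, whenever the sites involved belong to $R$:
\begin{enumerate}
\item if $z,z+v$ is a defect of level $l$, then $2^{dl}\le C\delta(z)^q$;
\item $|\psi(z)|\le C\big(|h(z+e_1)-h(z)|+\delta(z)\big)$;
\item if $z\equiv\one$, then $|(h-\psi)(z+e_1)-(h-\psi)(z-e_1)-2\mu(z)|\le C\delta(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each edge $b=(z,z+e_i)$, choose $j$ and $y$ which realize $\delta_b$. Put $\pi_b(z)=\pi^j(y)$ and $\pi_b(z+e_i)=\pi^j(y+e_i)$. Put $m_b=\sigma_j(y_1+1)-\sigma_j(y_1)$ if $i=1$, and $m_b=0$ otherwise. Then
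\begin{equation}\label{edge}
\big|h(z+e_i)-h(z)-m_b-\theta_{z+e_i}\cdot\pi_b(z+e_i)+\theta_z\cdot\pi_b(z)\big|=\delta_b .
\end{equation}
The increments of $h$ around a unit square add up to zero, and the four corners are distinct modulo $2$. So \eqref{edge} and \eqref{hash} show that, at each corner, the patterns proposed by the two sides differ by at most $C$ times the sum of the four numbers $\delta_b$. Two parallel edges at a site can be compared through a perpendicular one. Hence
\begin{equation}\label{agree}
|\pi_b(z')-\pi_{b'}(z')|\le C\delta(z)\qquad\text{if $|z'-z|_\infty\le1$ and the edges $b,b'$ contain $z'$}.
\end{equation}
Let $\pi(z)=\pi_{(z,z+e_1)}(z)$. We assign to $z$ the central tile of $\pi(z)$, and we set $\psi(z)=\theta_z\cdot\pi(z)$. Property (2) follows from \eqref{edge} and \eqref{hash}.

For (1), join $z$ to $z+v$ by a shortest lattice path. All its sites are within sup-distance $1$ of both $z$ and $z+v$. The two patterns of an edge of this path assign the same tile to $z+v$. By \eqref{agree}, the tile which $\pi(z)$ assigns to $z+v$ is within $C\delta(z)$ of the actual tile at $z+v$. The card $\inn_v$ of the former is $\out_v(z)$. So a defect of level $l$ forces $\lambda^l\le C\delta(z)$, which is (1).

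For (3), let $b=(z,z+e_1)$ and $b'=(z-e_1,z)$. By \eqref{edge} and \eqref{agree}, the increments of $h-\psi$ along these edges are within $C\delta(z)$ of $m_b$ and $m_{b'}$. Since $z\equiv\one$, the central cards of $\pi_b(z)$ and $\pi_{b'}(z)$ have rank $0$. Thus $m_b=\mu^+(z)$, and $m_{b'}=\mu^-(z)$ unless these two cards differ. In that case $C\delta(z)\ge1$ by \eqref{agree}, and (3) holds as well.
\end{proof}

\subsection{The composite}
To each site $z$ and each edge $b=(z,z+e_i)$ we associate the \emph{node} and the \emph{link}
\[
A_z=z+(-\tfrac14,\tfrac14)^d,\qquad L_b=z+\{x:\tfrac14<x_i<\tfrac34,\ |x_l|<\tfrac18\text{ for }l\ne i\}.
\]
These sets are disjoint, and the links have disjoint closures. Let $M_i\in\M^{2\times d}$ have rows $e_i$ and $e_{i'}$, for some $i'\ne i$. Define closed sets $K(x)\subset\M^{N\times d}$ as follows.
\begin{itemize}
\item On a node, $K(x)$ consists of the matrices whose first row vanishes.
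\item On $L_b$, $K(x)=K_b$ consists of the matrices whose first two rows equal $2tM_i$ for some $t\in\mathcal I_b$.
\item Elsewhere, $K(x)=\M^{N\times d}$.
\end{itemize}
Taking a measurable nearest point and applying Lemma \ref{rigid}, we get
\begin{equation}\label{link}
\dist\big((Dw)_{L_b},K_b\big)\le C\|\dist(Dw,K_b)\|_{L^q(L_b)}\qquad\text{for all }w\in W^{1,1}(L_b,\R^N).
\end{equation}
Let $e(x,\cdot)$ be the quasiconvex envelope of $\dist^q(\cdot,K(x))$. By Dacorogna's formula \cite[Theorem 6.9]{Da} and \eqref{link} on the links, and by convexity elsewhere,
\begin{equation}\label{env}
c\dist^q(\xi,K(x))\le e(x,\xi)\le\dist^q(\xi,K(x)).
\end{equation}
For a constant $\Lambda$ to be chosen, we define
\[
f(x,\xi)=|\xi|^p+\Lambda e(x,\xi).
\]
This integrand has the structure required in Theorem \ref{thmlarge}. We test it on the maps
\[
u_T(x)=(\dist(x_1,2T\Z),0,\dots,0),\qquad u_\pm(x)=(\pm x_1,0,\dots,0).
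\]

\begin{lemma}\label{upper}
There is $C_2$, independent of $\Lambda$, $U$ and $T$, such that $F''(u_T)\le C_2|U|$ along $\e_k=2^{-k}T$, and $F''(u_\pm)\le C_2|U|$ along every sequence $\e_k\to0$.
\end{lemma}
\begin{proof}
Fix $j$. Let $\gamma\colon\R\to\R$ be the continuous function which equals $l$ on $[l-\frac14,l+\frac14]$ for $l\in\Z$ and is affine in between. Let $w^1(x)$ be the multilinear interpolation of $H^j$, evaluated at $(\gamma(x_1),\dots,\gamma(x_d))$. Then $Dw^1=0$ on the nodes, and $Dw^1=2t_be_i$ on $L_b$, where $t_b\in\mathcal I_b$ is the increment of $H^j$ along $b$. Let $w^2=\sum_b2t_b\phi_b$, where the $\phi_b$ are translates of $d$ fixed smooth functions, have disjoint compact supports, and satisfy $D\phi_b=e_{i'}$ on $L_b$. Set the other components equal to zero. At points $x$ for which all sites within sup-distance $3$ belong to $Y$, we have $Dw(x)\in K(x)$ and
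\begin{equation}\label{wbound}
|Dw(x)|+|w(x)-(\sigma_j(x_1),0,\dots,0)|\le C\max_{|y-x|_\infty\le3}|\pi^j(y)| .
\end{equation}

We take $u_k(x)=\e_kw(x/\e_k+z_k)$, with $j=j_k$ and $z_k\in2\Z^d$ chosen as follows. For $u_T$, let $j_k=k$ and $z_k=x_0/\e_k$, where $x_0\in2T\Z^d$ is such that $\overline U+x_0\subset\{0<x_1<x_2\}$. For $u_\pm$, let $A=8\sup_U|x|$, choose $j_k$ with $A\le2^{j_k}\e_k<2A$, and let $z_k=(2\mp1)2^{j_k-1}e_1+2^{j_k+2}e_2$. In each case $\e_k\sigma_{j_k}(x_1/\e_k+z_k\cdot e_1)$ agrees on $U$ with the first component of the target map, up to a constant which we subtract from $u_k$.

Let $Y_k$ be the set of sites within sup-distance $4$ of $U/\e_k+z_k$. For large $k$, it lies in $Y$ and in a ball of radius $O(1/\e_k)$ about the origin. The condition $n_v(y)\ge n$ defines a $2^n\Z^d$-periodic set of density $2^{-n(d-1)}$. This set misses $Y_k$ unless $2^n=O(1/\e_k)$. Therefore $\e_k^d\#\{y\in Y_k:n_v(y)\ge n\}$ is $O(2^{-n(d-1)})$ uniformly in $n$ and $k$, and for fixed $n$ it tends to $|U|2^{-n(d-1)}$. By dominated convergence,
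\[
\limsup_k\e_k^d\sum_{y\in Y_k}\lambda^{pn_v(y)}\le|U|\sum_{n\ge0}2^{n(dp/q-d+1)} .
\]
The series converges because $q>pd/(d-1)$. By \eqref{size} and \eqref{wbound}, $\limsup_k\int_U|Du_k|^p\le C_2|U|$, and $u_k$ converges to the target map in $L^p$. Since $e(x/\e_k,Du_k)=0$, the lemma follows.
\end{proof}

\begin{lemma}\label{lower}
There is $c_2>0$, independent of $\Lambda$ and $U$, and for each $U$ there is $T_0>0$, such that the following holds. If $0<T\le T_0$ and $2^{n_k}\e_k\to\frac32T$ for some integers $n_k\to\infty$, then $F'(u_T)\ge c_2\Lambda|U|$.
\end{lemma}
\begin{proof}
Let $u_k\to u_T$ in $L^1(U)$. Passing to a subsequence, we may assume that the energies converge to a finite limit, so that $Du_k$ is bounded in $L^p$. For small $T$, at least half of $U$ is covered by disjoint cubes $Q\subset U$ of side $50T$. By \eqref{env}, it suffices to bound
\[
\eta:=\liminf_k\fint_Q\dist^q\big(Du_k,K(x/\e_k)\big)\dx
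\]
from below by a positive constant independent of $\Lambda$, $U$, $T$ and $Q$. We may assume that $\eta$ is small and that it is a limit.

Let $w=u_k(\e_k\,\cdot)/\e_k$, and let $h(z)$ be the mean of $w^1$ on $A_z$. For $b=(z,z+e_i)$, the mean of $\partial_iw^1$ on $L_b$ is twice the difference of the means of $w^1$ on the two end faces. By the trace and Poincar\'e inequalities, these means differ from $h(z)$ and $h(z+e_i)$ by at most $C\|Dw^1\|_{L^q(A_z\cup A_{z+e_i})}$. Together with \eqref{link}, this gives
\[
\delta_b^q\le C\int_{A_z\cup L_b\cup A_{z+e_i}}\dist^q(Dw,K(x))\dx .
\]
Let $z_*$ be a site nearest to the center of $Q/\e_k$, and let $R=\{|z-z_*|_\infty\le2^{n_k+4}\}$. The side of $\e_kR$ tends to $48T$, so $\limsup_k2^{-n_kd}\sum_{z\in R}\delta(z)^q\le C\eta$. By part (1) of Lemma \ref{decode}, Proposition \ref{tiling} applies for large $k$. It gives cubes $P_1,P_2$ on which the averages of $\mu$ are within $C\eta+o(1)$ of integers. Along a subsequence, $\e_kP_1$ and $\e_kP_2$ converge to cubes $Q_1$ and $Q_2=Q_1+\frac32Te_1$ of side $\frac32T$. They lie in the cube $Q'$ of side $40T$ concentric with $Q$.

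Define $h_k$, $\mu_k$ and $\delta_k$ on $Q'$ by giving them the values $\e_k(h-\psi)(z-e_1)$, $\mu(z)$ and $\delta(z)$ on the cube $\e_k(z+[-1,1)^d)$, for each $z\equiv\one$. By the Poincar\'e inequality and part (2) of Lemma \ref{decode}, $h_k\to u_T^1$ in $L^1(Q')$. By part (3),
\[
\Big|\frac{h_k(\cdot+2\e_ke_1)-h_k}{2\e_k}-\mu_k\Big|\le C\delta_k .
\]
These difference quotients are thus bounded in $L^q$, and they converge weakly to $\partial_1u_T^1$ locally in $Q'$. Averaging over $\e_kP_i$ and passing to the limit, we obtain
\begin{equation}\label{integer}
\dist\Big(\fint_{Q_i}\partial_1u_T^1\dx,\ \Z\Big)\le C(\eta+\eta^{1/q}),\qquad i=1,2 .
\end{equation}

On the other hand, the slope $\varsigma(t)=\pm1$ of $\dist(t,2T\Z)$ satisfies $\varsigma(t+T)=-\varsigma(t)$. So for every $t_0$,
\[
\int_{t_0}^{t_0+3T/2}\varsigma=-\int_{t_0-T/2}^{t_0}\varsigma,\qquad\int_{t_0+3T/2}^{t_0+3T}\varsigma=\int_{t_0}^{t_0+T/2}\varsigma .
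\]
The function $\varsigma$ is constant on at least one of the intervals $(t_0-T/2,t_0)$ and $(t_0,t_0+T/2)$. Hence one of the two averages in \eqref{integer} equals $\pm\frac13$. This bounds $\eta$ from below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlarge}]
Choose $\Lambda$ with $c_2\Lambda>2C_2$. For $T\le T_0$, Lemmas \ref{upper} and \ref{lower} give
\[
F''(u_T)\le C_2|U|\quad\text{along }\e_k=2^{-k}T,\qquad F'(u_T)>2C_2|U|\quad\text{along }\e_k=\tfrac32\,2^{-k}T .
\]
This proves (1).

Suppose that $(\e_k)$ and $\varphi$ are as in (2). The identity $F'=F''=\int_U\varphi(x,Du)\dx$ on piecewise affine maps passes to subsequences. We can choose a subsequence and integers $n_k$ such that $2^{n_k}\e_k\to\frac32T$ for some $T\in(0,T_0]$. At a.e.\ point, $Du_T$ equals $Du_+$ or $Du_-$. Therefore
\[
c_2\Lambda|U|\le\int_U\varphi(x,Du_T)\dx\le\int_U\varphi(x,Du_+)\dx+\int_U\varphi(x,Du_-)\dx\le2C_2|U|,
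\]
which contradicts the choice of $\Lambda$.
\end{proof}

\end{document}
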